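# The Campana–Peternell conjecture for manifolds with a torus action with isolated fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth projective variety is rational homogeneous if and only if its tangent bundle is nef and it admits a $\mathbb C^*$-action with finitely many fixed points. There is no restriction on the dimension, the Picard number or the weights. The Campana–Peternell conjecture follows for all spherical varieties and, by an extension of the argument, for varieties of complexity one. We also prove a singular LeBrun–Salamon theorem: a singular contact Fano variety is a finite cover of a projectivized nilpotent orbit closure if and only if it has a $\mathbb C^*$-action with finitely many fixed points.

## 1. Introduction

We work over $\mathbb C$. For a vector bundle $\mathcal E$, $\mathbb P(\mathcal E)$ is the space of lines in $\mathcal E$.

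### Background

Occhetta, Romano, Solá Conde and Wiśniewski [ORSW] proved that a contact Fano manifold with reductive automorphism group of large rank is homogeneous. Their goal, the LeBrun–Salamon conjecture, has since been proved by OpenAI [OA1] and by Hu, Liu and Wan [HLW]; see also [Fu]. These theorems concern smooth varieties whose contact line bundle $L$ is ample. Two larger problems remain.

The first allows $L$ to be nef. The basic contact manifold is then $\mathbb P(T^*X)$, on which $L$ is nef exactly when $T_X$ is nef.

**Conjecture (Campana–Peternell [CP]).** A Fano manifold with nef tangent bundle is rational homogeneous.

This is known in dimension at most five, by work of Campana–Peternell, Mok, Hwang, Watanabe and Kanemitsu, and in dimension six [OA2]. It is also known when $\rho(X)>\dim X-5$ [Kan]. In the presence of a group action, the best results known to me cover:

- horospherical varieties (Li [Li]);
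- varieties of Picard number one with a $\mathbb C^*$-action of bandwidth one (Occhetta–Romano–Solá Conde [ORS]);
- varieties of Picard number one with a $\mathbb C^*$-action whose tangent weights are all $0,\pm1$ and which has an isolated extremal fixed point (Occhetta–Solá Conde [OS]).

Call $X$ *convex* if $H^1(\mathbb P^1,f^*T_X)=0$ for every $f:\mathbb P^1\to X$. Pandharipande [Pa] asked whether convex rationally connected manifolds are homogeneous, and proved this for complete intersections.

The second problem allows singularities, as in Śmiech [Sm]. The models are projectivized nilpotent orbit closures and their covers. Namikawa [Na] characterized these by hypotheses on the generation of the coordinate ring in degree one. The difficulty is to produce the functions of degree one.

### Results

**Theorem A.** *Let $X$ be a smooth projective variety with a $\mathbb C^*$-action.*

1. *If the fixed locus is finite, the following are equivalent:*
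   - *(a) $X$ is rational homogeneous;*
   - *(b) $T_X$ is nef;*
   - *(c) $X$ is convex;*
   - *(d) $T_X$ is nef on the closure of every one-dimensional orbit.*
2. *If the fixed locus has dimension at most one, $X$ is Fano and $T_X$ is nef, then $X$ is rational homogeneous.*

Every rational homogeneous variety has a $\mathbb C^*$-action with finite fixed locus, so (1) characterizes all of them.

The *complexity* of an action of a connected reductive group is the smallest codimension of an orbit of a Borel subgroup. Spherical varieties are those of complexity zero.

**Corollary.** *A smooth projective spherical variety that is convex, or has nef tangent bundle, is rational homogeneous. The Campana–Peternell conjecture also holds for varieties of complexity one.*

For big tangent bundles we can use arbitrary vector fields, including nilpotent ones.

**Theorem B.** *Let $X$ be a smooth projective variety with $T_X$ nef and big. The following are equivalent:*

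- *(a) $X$ is rational homogeneous;*
- *(b) $X$ has a vector field with finitely many zeros;*
- *(c) a connected solvable linear algebraic group $B$ acts on $X$, and $T_X|_{X^B}$ is globally generated.*

For the singular problem, let $W=\operatorname{Spec}R$ be a symplectic variety of dimension $2n\ge2$ in the sense of Beauville [Be]. Thus $W$ is normal, and its symplectic form $\omega$ extends regularly to every resolution. Assume that:

- $R=\bigoplus_{k\ge0}R_k$ with $R_0=\mathbb C$;
- $\omega$ has weight one;
- $\mathbb C^*$ acts freely on $W\setminus\{0\}$.

We call $Z=\operatorname{Proj}R$ a *singular contact Fano variety*. The smooth ones are the usual contact Fano manifolds. The Poisson bracket makes $\mathfrak g=R_1$ a Lie algebra, with moment map $\mu:W\to\mathfrak g^*$.

**Theorem C.** *The following are equivalent:*

- *(a) $\mathfrak g$ is semisimple and $\mu$ is a finite map onto a nilpotent orbit closure;*
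- *(b) $Z$ has a $\mathbb C^*$-action with finitely many fixed points;*
- *(c) some connected solvable linear algebraic group acts on $Z$ with finitely many fixed points.*

I do not prove the Campana–Peternell conjecture without a symmetry hypothesis. However, for big tangent bundles the method reduces it to a standard conjecture.

**Conjecture (Ambro [Am], Kawamata [Kaw]).** If $(V,\Delta)$ is a projective klt pair and $D$ is a nef Cartier divisor with $D-K_V-\Delta$ nef and big, then $H^0(V,D)\ne0$.

**Theorem D.** *Assume the Ambro–Kawamata conjecture in dimensions at most $2n-1$. Then every smooth projective $n$-fold with nef and big tangent bundle is rational homogeneous. Moreover, (a) of Theorem C holds for every singular contact Fano variety of dimension $2n-1$.*

J. Wang [Wa] has announced that a nef tangent bundle on a Fano manifold is always big. We do not use this statement. We prove the cases we need in Section 4.

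### Method

Suppose $K_Y\sim-nL$, and let $\mathfrak b$ be the base ideal of $|L|$. If $|L|$ has a base point, we prove two incompatible bounds on the log canonical threshold:

$$\operatorname{lct}(\mathfrak b)\le n\quad\text{(from the contact structure)},\qquad \operatorname{lct}(\mathfrak b)\ge n+1\quad\text{(from the group action)}.$$

The second bound rests on a non-vanishing theorem for solvable group actions, Proposition 2.2.

Lifting sections from a log canonical place is the Kawamata–Shokurov method, and its use on base loci follows [Am, Kaw]. The idea of obtaining sections from extremal fixed components comes from [BW, ORSW].

## 2. Non-vanishing and base loci

Throughout, $B$ is a connected solvable linear algebraic group, and fixed loci are given their reduced structure. We use the following standard facts.

- Every line bundle on a normal projective $B$-variety is $B$-linearizable. Hence base ideals are $B$-invariant. By Borel's fixed point theorem, every non-empty complete linear system has a $B$-invariant member.
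- Projective $B$-equivariant log resolutions exist. Since $B$ is connected, it preserves each component of an invariant divisor.
- (Kawamata–Viehweg vanishing.) If $A$ is an ample $\mathbb Q$-divisor on a smooth projective variety $V$, and its fractional part has simple normal crossing (snc) support, then $H^1(V,K_V+\lceil A\rceil)=0$.

**Definition.** A *$B$-triple* $(V,\Delta,L)$ consists of:

- a smooth projective $B$-variety $V$;
- a $\mathbb Q$-divisor $\Delta$ with $B$-invariant snc support and all coefficients $<1$, possibly negative;
- a nef Cartier divisor $L$ such that $L-K_V-\Delta$ is ample.

The triple *has a section* if $H^0(V,L+\lceil-\Delta\rceil)\neq0$. Note that $\lceil-\Delta\rceil\ge0$.

**Lemma 2.1.** *Let $V$ be a smooth projective $B$-variety and $L$ a nef Cartier divisor. Let $\Delta,\Gamma,N$ be $\mathbb Q$-divisors supported on a $B$-invariant snc divisor. Assume that the coefficients of $\Delta$ are $<1$, that $\Gamma,N\ge0$, and that $\Gamma\ne0$. Let $c$ be the largest number such that all coefficients of $\Delta+c\Gamma$ are $\le1$. Suppose that*

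$$L-K_V-\Delta-t\Gamma-\delta N$$

*is ample for all sufficiently small $\delta>0$ and all $t\in[0,c]$.*

*Then there are a component $E$ of $\Gamma$ and a $B$-triple $(E,\Delta_E,L|_E)$ with the following property. If this triple has a section, then there are an integral divisor $P$, with $0\le P\le\lceil-\Delta\rceil$ and $E\not\subset\operatorname{Supp}P$, and a section of $L+P$ that does not vanish identically on $E$.*

*Proof.* Fix a small rational $\delta>0$ such that $\Delta+\delta N$ has coefficients $<1$. Let $t\in(0,c]$ be the largest number such that $\Theta=\Delta+\delta N+t\Gamma$ has coefficients $\le1$. The components of $\Theta$ with coefficient one belong to $\Gamma$. Let $E$ be one of them and $E'$ the sum of the others.

Put $\Delta_1=\Theta-E-\varepsilon E'$, with $\varepsilon>0$ small and rational. Then $\Delta_1$ has coefficients $<1$, does not contain $E$, and is $\ge\Delta$ along every prime divisor other than $E$. Also $L-K_V-E-\Delta_1$ is ample. Therefore $P=\lceil-\Delta_1\rceil$ satisfies $0\le P\le\lceil-\Delta\rceil$ and does not contain $E$.

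Put $\Delta_E=\Delta_1|_E$. By adjunction and the snc condition, $(E,\Delta_E,L|_E)$ is a $B$-triple and $\lceil-\Delta_E\rceil=P|_E$. Kawamata–Viehweg vanishing gives $H^1(V,L+P-E)=0$. So

$$H^0(V,L+P)\longrightarrow H^0(E,L|_E+\lceil-\Delta_E\rceil)$$

is surjective. ∎

**Proposition 2.2.** *A $B$-triple $(V,\Delta,L)$ such that $L|_{V^B}$ is globally generated has a section.*

*Proof.* We use induction on $\dim V$. If $B$ acts trivially, then $L$ is globally generated and we are done. This includes the case $\dim V=0$. Assume the action is non-trivial. Put $A=L-K_V-\Delta$, and choose $k$ with $kA$ very ample.

*Step 1: an invariant divisor.* We choose a subgroup $H\subset B$, isomorphic to $\mathbb G_a$ or $\mathbb G_m$ and acting non-trivially. We also choose a $B$-invariant divisor $D\in\frac1k|kA|$.

If the unipotent radical of $B$ acts non-trivially, take $H\cong\mathbb G_a$ inside it, and take any invariant $D$.

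Otherwise $B$ acts through a maximal torus $T$. Take $H\cong\mathbb G_m$ in $T$, and consider the rational map $v\mapsto\lim_{s\to0}s\cdot v$ defined by $H$. The $T$-eigenvectors span $H^0(V,kA)$, so one of them does not vanish identically on the image of this map. Let $kD$ be its divisor.

View $H$ as $\mathbb P^1\setminus\{\infty\}$ or $\mathbb P^1\setminus\{0,\infty\}$. In both cases:

$$\text{the extended orbit map }\mathbb P^1\to V\text{ of a general point sends }0\text{ outside }D.\tag{1}$$

Take an equivariant log resolution $g:V'\to V$ of the union of the supports of $\Delta$ and $D$. Write

$$K_{V'}+\Delta'=g^*(K_V+\Delta),\qquad\Gamma=g^*D.$$

The coefficients of $\Delta'$ are $<1$ [KM, Cor. 2.31]. Choose an effective exceptional $\mathbb Q$-divisor $N$ with $g^*A-N$ ample. Let $S$ be a reduced invariant snc divisor containing the supports of $\Delta'$, $\Gamma$ and $N$. Put $\Theta=\Delta'+\Gamma$, so that $K_{V'}+\Theta\sim_{\mathbb Q}g^*L$.

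*Step 2: some coefficient of $\Theta$ exceeds one.* Suppose instead that $\Theta\le S$.

Choose a smooth locally closed hypersurface $\Sigma\subset V'\setminus S$ transverse to the $H$-orbits. The action map $H\times\Sigma\to V'\setminus S$ is étale. After shrinking $\Sigma$, it extends to a morphism $h:\mathbb P^1\times\Sigma\to V'$. With $\Sigma_q=\{q\}\times\Sigma$, the ramification formula reads

$$h^*(K_{V'}+\Theta)=K_{\mathbb P^1\times\Sigma}+a_0\Sigma_0+a_\infty\Sigma_\infty.$$

If $h(\Sigma_q)\not\subset S$, then $a_q\le0$. If $h(\Sigma_q)\subset S$, then, since logarithmic forms pull back to logarithmic forms,

$$a_q\le1-\operatorname{ord}_{\Sigma_q}h^*(S-\Theta).$$

Hence $a_\infty\le1$. By (1), $h(\Sigma_0)$ is not contained in $\Gamma$. So every component of $S$ containing it has coefficient $<1$ in $\Theta$, and $a_0<1$.

On a fibre $\mathbb P^1\times\{\sigma\}$, the degree of $h^*g^*L$ is therefore $-2+a_0+a_\infty<0$. This contradicts the nefness of $L$.

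*Step 3: induction.* By Step 2, the number $c$ of Lemma 2.1 for $(\Delta',\Gamma)$ is $<1$. For $0\le t\le c$ and $0<\delta\le1-c$, the divisor

$$g^*L-K_{V'}-\Delta'-t\Gamma-\delta N\equiv(1-t-\delta)g^*A+\delta(g^*A-N)$$

is ample. Lemma 2.1 gives a $B$-triple $(E,\Delta_E,g^*L|_E)$ of smaller dimension.

Since $g(E^B)\subset V^B$, this triple has a section by induction. Hence $H^0(V',g^*L+\lceil-\Delta'\rceil)\ne0$. As $g_*\lceil-\Delta'\rceil=\lceil-\Delta\rceil$, pushing forward an effective divisor finishes the proof. ∎

For a non-zero proper ideal sheaf $\mathfrak b$ on a variety $Y$ with canonical singularities, recall that

$$\operatorname{lct}(\mathfrak b)=\min_E\frac{1+\operatorname{ord}_EK_{V/Y}}{\operatorname{ord}_E\mathfrak b}.$$

Here $E$ runs over the prime divisors on resolutions $V\to Y$ with $\operatorname{ord}_E\mathfrak b>0$. The minimum is attained on every log resolution of $\mathfrak b$.

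**Proposition 2.3.** *Let $Y$ be a projective $B$-variety with canonical singularities. Let $L$ be a nef and big Cartier divisor with $K_Y\sim-nL$, where $n\ge1$. Suppose that $L|_{Y^B}$ is globally generated. Then $|L|\neq\emptyset$. If $|L|$ has a base point, its base ideal satisfies $\operatorname{lct}(\mathfrak b)\ge n+1$.*

*Proof.* Take an equivariant resolution $\nu:V\to Y$. The divisor $Q=K_{V/Y}$ is integral, effective and exceptional.

By Kodaira's lemma and Borel's theorem, there is an effective $B$-invariant $\mathbb Q$-divisor $N$ with $\nu^*L-N$ ample. This persists on higher equivariant models, after adding a small effective exceptional divisor to the pullback of $N$. So we may assume that $Q+N$ has snc support.

For small $\delta>0$, $(V,\delta N-Q,\nu^*L)$ is a $B$-triple and $\lceil Q-\delta N\rceil=Q$. Proposition 2.2 gives

$$H^0(Y,L)=H^0(V,\nu^*L+Q)\neq0.$$

Now suppose that $|L|$ has a base point and that $c=\operatorname{lct}(\mathfrak b)<n+1$. Passing to a higher model, write $|\nu^*L|=|M|+F$, where $|M|$ is free, $\mathfrak b\mathcal O_V=\mathcal O_V(-F)$, and $Q+N+F$ has invariant snc support.

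We apply Lemma 2.1 with $\Delta=-Q$ and $\Gamma=F$. Its threshold is $c$. For $0\le t\le c$ and $0<\delta\le n+1-c$, the divisor

$$\nu^*L-K_V+Q-tF-\delta N\equiv(n+1-t-\delta)\nu^*L+tM+\delta(\nu^*L-N)$$

is ample. We obtain a $B$-triple on a component $E$ of $F$. It has a section by Proposition 2.2.

Thus there is a section of $\nu^*L+P$ that is non-zero on $E$, where $0\le P\le Q$. Since $P$ is exceptional, every section of $\nu^*L+P$ comes from $H^0(Y,L)$. All such sections vanish on $E\subset F$, a contradiction. ∎

## 3. Proof of Theorem B

For a smooth projective variety $X$ of dimension $n\ge1$, put

$$p:Y=\mathbb P(T^*X)\to X,\qquad L=\mathcal O_Y(1).$$

Then $\dim Y=2n-1$, $K_Y=-nL$ and $H^0(Y,L)=H^0(X,T_X)$. By definition, $T_X$ is nef or big when $L$ is.

Assume that $L$ is nef and big. Kawamata–Viehweg vanishing gives $H^1(X,\mathcal O_X)=H^1(Y,\mathcal O_Y)=0$. In particular, $G=\operatorname{Aut}^0(X)$ is a linear algebraic group.

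*(a)⇒(b).* Use a regular one-parameter subgroup of a maximal torus.

*(b)⇒(c).* Let $B\subset G$ be the Zariski closure of the flow of the vector field. It is connected and commutative, and $X^B$ is finite.

*(c)⇒(a).* Since $Y^B\subset p^{-1}(X^B)$, the bundle $L|_{Y^B}$ is globally generated. So Proposition 2.3 applies.

Suppose that some $G$-orbit $O\subset X$ has dimension $<n$. Every global vector field is tangent to $O$. Hence every section of $L$ vanishes on the projectivized conormal bundle $\mathbb P(N^*_{O/X})\subset Y$.

This is a non-empty smooth locally closed subvariety of codimension exactly $n$. The order of vanishing along it is a divisorial valuation of log discrepancy $n$, and its value on $\mathfrak b$ is at least one. Thus $\operatorname{lct}(\mathfrak b)\le n$, contradicting Proposition 2.3.

So $G$ acts transitively. Since $G$ is linear and $X$ is projective, $X$ is rational homogeneous. ∎

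## 4. Bigness and the proof of Theorem A

Let $\mathbb C^*$ act non-trivially on $X$. We use the Białynicki-Birula decomposition [BB].

For a fixed component $F'$, its *cell* is the set of $q\in X$ with $\lim_{s\to0}s\cdot q\in F'$. The codimension of the cell is the number of positive weights on $T^*X|_{F'}$.

There is a unique fixed component $F$ such that all weights on $T^*X|_F$ are non-negative. The map $q\mapsto\lim_{s\to\infty}s\cdot q$ is a dominant rational map $X\dashrightarrow F$.

**Proposition 4.1.** *Suppose that $T_X$ is nef. Assume either that $F$ is a point, or that $F\cong\mathbb P^1$ and every fixed component has dimension at most one. Then $T_X$ is big.*

*Proof.* Put $e=\dim F\in\{0,1\}$ and $\Lambda=p^{-1}(F)$. Then $\Lambda$ has codimension $n-e$ in $Y$. The weights on $T^*X|_F$ are at least $1-e$. The weights on the normal bundle of $F$ lie in $[-a,-1]$ for some $a\ge1$.

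Fix an ample linearized line bundle $A$ on $X$. Let $C$ bound the absolute values of its weights at fixed points. For an integer $m>2C$, the divisor $L_m=mL+p^*A$ is ample, because $L$ is nef and $p$-ample. Choose $k$ with $kL_m$ very ample.

A fixed point $y\in Y$ is a line in a cotangent space. Let $w(y)$ be the weight of $\mathbb C^*$ on that line. View sections of $kL_m$ as functions on the total space of $L_m^{-1}$, and say that $\sigma$ has weight $d$ if $\sigma(s\cdot u)=s^d\sigma(u)$. If such a section is non-zero at a fixed point $y$, then

$$|d-km\,w(y)|\le kC.\tag{2}$$

Let $\mathcal S\subset H^0(Y,kL_m)$ be the span of the sections of weight at most $k(C-em)$.

*Step 1: the base locus of $\mathcal S$ has codimension at least $n-e$.* For $y\in Y$, put $y_0=\lim_{s\to0}s\cdot y$. Some eigensection is non-zero at $y_0$, and hence at $y$. If $w(y_0)\le-e$, this section lies in $\mathcal S$ by (2). So every base point $y$ satisfies $w(y_0)\ge1-e$.

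Let $q$ lie in the cell of $F'$. The pullback of $T^*X$ along the extended orbit map $\mathbb A^1\to X$ of $q$ is an equivariant vector bundle on $\mathbb A^1$. It is therefore equivariantly isomorphic to the product of $\mathbb A^1$ with its fibre at $0$.

It follows that the covectors $\xi\in T_q^*X$ whose class $y=[\xi]$ has $w(y_0)\ge1-e$ form, together with zero, a linear subspace. Its dimension is the number of weights $\ge1-e$ on $T^*X|_{F'}$.

As $q$ runs over the cell, these subspaces sweep out a set of dimension at most $n$ if $e=0$, and at most $n+\dim F'\le n+1$ if $e=1$. Projectivizing proves the claim.

*Step 2: every section in $\mathcal S$ vanishes along $\Lambda$ to order at least $k(m-2C)/a$.* Let $\sigma\in\mathcal S$ be an eigensection of weight $d$, with order $j$ along $\Lambda$. At a general point $x\in F$, its leading term is a non-zero polynomial on

$$N_{F/X,x}\times T_x^*X\times A_x^{-1}$$

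of multidegree $(j,km,k)$ and weight $d$. Therefore

$$-aj+km(1-e)-kC\le d\le k(C-em).$$

This gives $aj\ge k(m-2C)$.

*Step 3: intersection numbers.* By Step 1, $n-e$ general members of $\mathcal S$ intersect properly. By Step 2 and [Ful, Cor. 12.4], their effective intersection cycle contains $\Lambda$ with multiplicity at least $(k(m-2C)/a)^{n-e}$. Since $L$ is nef,

$$(kL_m)^{n-e}\cdot L^{n-1+e}\ \ge\ \left(\frac{k(m-2C)}a\right)^{n-e}\bigl(L^{n-1+e}\cdot\Lambda\bigr).$$

The last factor is $1$ if $e=0$. If $e=1$, it is $\deg T_X|_F\ge2$, because $N_{F/X}$ is a quotient of a nef bundle. Divide by $(km)^{n-e}$ and let $m\to\infty$. We get $L^{2n-1}\ge a^{-(n-e)}>0$, so $L$ is big. ∎

**Proof of Theorem A(1).** We may assume $\dim X>0$. The implications (a)⇒(b)⇒(c) are immediate.

For (c)⇒(d), suppose that $f^*T_X$ has a negative summand for some $f:\mathbb P^1\to X$. After composing with a double cover of $\mathbb P^1$, that summand has non-zero $H^1$. This contradicts convexity.

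For (d)⇒(b), take the limit of a curve in $Y$ under the action on the Chow variety. The curve is numerically equivalent to an effective sum of invariant irreducible curves. Each of these maps to a point or to the closure of a one-dimensional orbit in $X$. So $L$ has non-negative degree on each of them.

For (b)⇒(a), the component $F$ is a point. Proposition 4.1 shows that $T_X$ is big, and Theorem B applies with $B=\mathbb C^*$. ∎

**Proof of Theorem A(2).** We may assume $\dim X\ge2$, so that the action is non-trivial. Since $X$ is rationally connected and dominates $F$, the component $F$ is a point or $\mathbb P^1$. By Proposition 4.1, $T_X$ is big.

By the basepoint-free theorem, $L$ is semiample. Hence

$$T^*X\longrightarrow\operatorname{Spec}\bigoplus_{k\ge0}H^0(Y,kL)$$

is a projective symplectic resolution. Its fibre over the vertex is, as a set, the zero section $X$. Fibres of projective symplectic resolutions have no odd rational cohomology [Kal, Thm. 2.12].

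By the Białynicki-Birula decomposition, the fixed components have no odd cohomology either. So they are points or smooth rational curves. A nef bundle on $\mathbb P^1$ is globally generated, and Theorem B applies. ∎

**Proof of the Corollary.** Let $T\subset B$ be a maximal torus and a Borel subgroup of the reductive group. Let $F'$ be a component of $X^T$.

Each $B$-orbit contains at most one $T$-fixed point. So the general $B$-orbit in $\overline{B\cdot F'}$ has codimension $\dim F'$. By Vinberg's theorem [Vi], the complexity of an irreducible $B$-stable subvariety is at most that of $X$. Hence $\dim X^T$ is at most the complexity of $X$.

A general one-parameter subgroup of $T$ has fixed locus $X^T$. Apply Theorem A. ∎

## 5. Proof of Theorem C

On a singular variety we replace the conormal bundle argument by a valuative one.

**Lemma 5.1.** *Let $K$ be a function field of transcendence degree $2n$, with a rational symplectic form $\omega$ and associated bracket $\{\ ,\ \}$. Let $\mathcal A\subset K$ be a finitely generated algebra with fraction field $K$. Let $0\ne f\in\mathcal A$ and $\varphi\in K^\times$ satisfy*

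$$\varphi\{\mathcal A,\mathcal A\}\subset\mathcal A,\qquad\frac\varphi f\{f,\mathcal A\}\subset\mathcal A.$$

*Let $E$ be a prime divisor on the normalization of $\operatorname{Spec}\mathcal A$ with $\operatorname{ord}_Ef>0$. Then*

$$1+\operatorname{ord}_E(\omega^n)\le n\operatorname{ord}_E\varphi.$$

*Proof.* Normalization is finite. So there are $a_1,\dots,a_{2n-1}\in\mathcal A$ whose restrictions to $E$ are algebraically independent. The form

$$\eta=da_1\wedge\dots\wedge da_{2n-1}\wedge\frac{df}f$$

has a pole of order exactly one along $E$.

Let $M$ be the matrix of the Poisson bivector in the coframe $da_1,\dots,da_{2n-1},df/f$. Up to a non-zero constant, $\eta=\operatorname{Pf}(M)\,\omega^n$. By hypothesis, $\varphi M$ has entries in $\mathcal A$. Thus

$$0\le\operatorname{ord}_E\operatorname{Pf}(\varphi M)=n\operatorname{ord}_E\varphi-1-\operatorname{ord}_E(\omega^n).\qquad∎$$

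Now let $W=\operatorname{Spec}R$ and $Z$ be as in Theorem C. Since the action is free, $L=\mathcal O_Z(1)$ is an ample line bundle and $W\setminus\{0\}\to Z$ is a principal $\mathbb C^*$-bundle. Normality gives $R_k=H^0(Z,kL)$.

Symplectic singularities are canonical, so $Z$ has canonical singularities. Contracting $\omega^n$ with the Euler vector field gives $K_Z\sim-nL$.

**Lemma 5.2.** *If $|L|$ is non-empty and has a base point, then $\operatorname{lct}(\mathfrak b)\le n$.*

*Proof.* Log canonical thresholds are unchanged by smooth surjective pullback. We may therefore work on $W\setminus\{0\}$, where $\mathfrak b$ is generated by $R_1$. The bracket has degree $-1$, so $\{R_1,R_1\}\subset R_1$. By the Leibniz rule, $\{\mathfrak b,\mathfrak b\}\subset\mathfrak b$.

Choose a prime divisor $E$ on the normalized blow-up of $\mathfrak b$ with $\operatorname{ord}_E\mathfrak b>0$. Its generic point lies over a chart $\operatorname{Spec}\mathcal A$, where $\mathcal A=\mathcal O(U)[\mathfrak b/f]$ for an affine open $U\subset W\setminus\{0\}$ and some $f\in\mathfrak b(U)$. There $\operatorname{ord}_Ef=\operatorname{ord}_E\mathfrak b$.

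For $a\in\mathcal O(U)$ and $b,b'\in\mathfrak b(U)$, the following elements lie in $\mathcal A$:

$$f\Bigl\{a,\frac bf\Bigr\}=\{a,b\}-\frac bf\{a,f\},\qquad\Bigl\{f,\frac bf\Bigr\}=\frac{\{f,b\}}f,$$

$$f\Bigl\{\frac bf,\frac{b'}f\Bigr\}=\frac{\{b,b'\}}f-\frac bf\,\frac{\{f,b'\}}f-\frac{b'}f\,\frac{\{b,f\}}f.$$

So Lemma 5.1 applies with $\varphi=f$. Since $\omega^n$ generates the canonical sheaf of $W$, the log discrepancy of $E$ is $1+\operatorname{ord}_E(\omega^n)$. It is therefore at most $n\operatorname{ord}_E\mathfrak b$. ∎

**Proof of Theorem C.** *(a)⇒(b).* The Lie algebra $\mathfrak g$ acts on each finite-dimensional space $R_k$. So the corresponding simply connected group acts on $W$ and $Z$. The fixed points of a maximal torus on the projectivized nilpotent cone are the finitely many root lines. As $Z\to\mathbb P(\mathfrak g^*)$ is finite and equivariant, a general one-parameter subgroup has finitely many fixed points on $Z$.

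*(b)⇒(c)* is trivial.

*(c)⇒(a).* By Proposition 2.3 and Lemma 5.2, $L$ is globally generated. So $R$ is finite over the Poisson subalgebra $R'$ generated by $\mathfrak g=R_1$. In other words, $\mu$ is finite.

The rest parallels Namikawa's results [Na], and we include a direct proof. The bracket on $K'=\operatorname{Frac}R'$ is non-degenerate, because $\mathbb C(W)/K'$ is a finite extension. Hence $\omega$ descends to $K'$.

Suppose that $\mathfrak a\subset\mathfrak g$ is a non-zero abelian ideal. Then $\mathfrak aR'$ is a non-zero proper ideal of $R'$. Take a prime divisor $E$ on its normalized blow-up along which this ideal vanishes. It lies over a chart $\mathcal A=R'[\mathfrak a/f]$ with $f\in\mathfrak a$.

The relations $\{\mathfrak g,\mathfrak a\}\subset\mathfrak a$ and $\{\mathfrak a,\mathfrak a\}=0$ give, on generators,

$$\{\mathcal A,\mathcal A\}\subset\mathcal A,\qquad f^{-1}\{f,\mathcal A\}\subset\mathcal A.$$

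Lemma 5.1 with $\varphi=1$ yields $1+\operatorname{ord}_E(\omega^n)\le0$.

Extend $\operatorname{ord}_E$ to a divisorial valuation of $\mathbb C(W)$. It has a centre on $W$, because $R$ is integral over $R'$. Under this extension, $1+\operatorname{ord}(\omega^n)$ is multiplied by the ramification index. So $\omega^n$ has a pole along a divisor over $W$, which contradicts the definition of a symplectic variety. Thus $\mathfrak g$ is semisimple.

Since $\mu$ is finite, the differentials of elements of $\mathfrak g$ span the cotangent space at a general point of $W$. Their Hamiltonian vector fields then span the tangent space. So the simply connected group with Lie algebra $\mathfrak g$ has an open orbit on $W$.

Consequently $\mu(W)$ is the closure of a single coadjoint orbit. This closure contains $0$, so the orbit is nilpotent. ∎

## 6. Proof of Theorem D

Suppose first that $T_X$ is nef and big. The basepoint-free theorem gives a crepant birational morphism $Y\to Z$ such that $L$ is the pullback of an ample Cartier divisor, again denoted $L$. This does not change $H^0(L)$ or the threshold of the base ideal.

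So in both cases of the theorem we have a variety $Z$ of dimension $2n-1$ with canonical singularities, with $L$ ample and $K_Z\sim-nL$. The Ambro–Kawamata conjecture gives $|L|\ne\emptyset$.

Suppose that $|L|$ has a base point. The conormal argument of Section 3, or Lemma 5.2, gives $c=\operatorname{lct}(\mathfrak b)\le n$. Neither argument uses a hypothesis on fixed points.

Take $k>c$ general members $D_i\in|L|$ and put $D=\frac ck\sum D_i$. By Bertini's theorem on a log resolution, $(Z,D)$ is log canonical but not klt, and all its log canonical centres lie in the base locus. Let $V$ be a minimal centre. The divisor

$$L-K_Z-D\sim_{\mathbb Q}(n+1-c)L$$

is ample. We use two standard results.

- By subadjunction [FG, Thm. 1.2], $V$ is normal, and there is an effective $\Delta_V$ such that $(V,\Delta_V)$ is klt and $K_V+\Delta_V\sim_{\mathbb Q}(K_Z+D)|_V$.
- By the vanishing theorem for log canonical centres [Fj, Thm. 11.1], $H^0(Z,L)\to H^0(V,L|_V)$ is surjective.

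The Ambro–Kawamata conjecture gives $H^0(V,L|_V)\ne0$. So some section of $L$ does not vanish on $V$, a contradiction.

Hence $L$ is globally generated. The conclusions follow as at the ends of Sections 3 and 5. ∎
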